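\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{Radiation of the energy-critical wave equation\\ without support assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study global solutions of the focusing energy-critical wave equation in dimensions $3\le d\le5$, with no assumption of symmetry, size, support or nondegeneracy. We show that travelling waves are the only ones whose energy stays within distance $o(|t|)$ of a timelike line as $t\to\pm\infty$. It follows that any other bounded global solution has a channel of energy,
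$$\int_{|x|>A+|t|}\left(|\partial_tu|^2+|\nabla u|^2\right)dx\ge\eta>0\quad\text{for all }t\ge0\text{ or all }t\le0,$$
unless it splits, along a sequence of times, into solitons with at least two different velocities and no radiation. As an application, we prove the rigidity conjecture of Duyckaerts, Kenig and Merle for solutions with the compactness property in dimensions 4 and 5. The argument also covers dimension 3, which was recently settled by Chen, Holmer and Shen.
\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u=|u|^{\frac4{d-2}}u,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1)\in\dot H^1\times L^2(\R^d),
\end{equation}
for real $u$ and $3\le d\le5$. We write $\partial u=(\partial_tu,\nabla u)$, and call $u$ \emph{bounded} if $\sup_t\|\partial u(t)\|_{L^2}<\infty$. The energy and the momentum
$$E=\int\Big(\frac12|\partial u|^2-\frac{d-2}{2d}|u|^{\frac{2d}{d-2}}\Big)dx,\qquad P=\int\partial_tu\,\nabla u\,dx$$
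are conserved. Each stationary solution $Q\in\dot H^1$ generates the \emph{travelling waves}
$$Q_\ell(t,x)=Q\big(B_\ell(x-\ell t)\big),\qquad B_\ell=(I-\ell\otimes\ell)^{-1/2},\quad|\ell|<1.$$
We count $0$ among them. The ground state $W=(1+\frac{|x|^2}{d(d-2)})^{1-d/2}$ has the least energy among nonzero stationary solutions.

Duyckaerts, Kenig and Merle \cite{DKM13} based their proof of radial soliton resolution in $d=3$ on the fact that a nonstationary radial global solution has a \emph{channel of energy}: for some $A\in\R$ and $\eta>0$,
\begin{equation}\label{channel}
\int_{|x|>A+|t|}|\partial u|^2dx\ge\eta\qquad\text{for all }t\ge0\text{ or for all }t\le0.
\end{equation}
Is the same true, without symmetry, of every global solution other than a travelling wave? Lei, Ren and Yang \cite[Theorem 1]{LRY} proved that it is, with any $A<0$, if the data are compactly supported, or if $d\in\{3,4\}$ and the data differ from those of a travelling wave on a compact set. Their method is unique continuation, and it starts from the region where the perturbation vanishes.

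The motivation in \cite{LRY} is the \emph{rigidity conjecture}. A solution has the \emph{compactness property} if its trajectory over its maximal lifespan is precompact in $\dot H^1\times L^2$ modulo translations and dilations. The conjecture asserts that it is then a travelling wave. Such solutions are global \cite{DKMglobal}. The conjecture was proved under a nondegeneracy assumption in \cite{DKMcompact}, and for the data described above in \cite{LRY}. Very recently, Chen, Holmer and Shen \cite[Corollary 1.6]{CHS} proved it in full for $d=3$. To our knowledge it has remained open for $d=4$ and $d=5$.

Our main result makes no assumption on the support or the decay of the data.

\begin{theorem}[Energy channels for general data]\label{main}
Let $3\le d\le5$, and let $u$ be a global solution of \eqref{nlw} which is not a travelling wave.
\begin{itemize}
\item[(A)] For every $\ell$ with $|\ell|<1$ there is $\e>0$ such that
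$$\int_{|x-\ell t|>\e|t|}|\partial u|^2dx$$
does not tend to $0$ as $|t|\to\infty$. If $u$ is bounded, then $\e$ can be chosen so that this integral has a positive lower bound for all $t\ge0$ or for all $t\le0$.
\item[(B)] If $u$ is bounded, then at least one of the following holds.
\begin{itemize}
\item[(B1)] The estimate \eqref{channel} holds for some $A\in\R$ and $\eta>0$.
\item[(B2)] Along a sequence of times tending to $+\infty$ or to $-\infty$, $u$ is a sum of decoupled travelling waves up to $o(1)$ in $\dot H^1\times L^2$, and at least two of these have different velocities. In this case $E^2-|P|^2>4E(W)^2$.
\end{itemize}
\end{itemize}
\end{theorem}

The next theorem takes the place of the support assumption in the proof. It is also a criterion for a channel with $A=0$.

\begin{theorem}[Decay of nonradiative data]\label{decay}
Let $3\le d\le5$, and let $u$ be a global solution for which \eqref{channel} with $A=0$ fails for every $\eta>0$. Then there is $Y\in L^2(\Sp;\R^{1+d})$, with $Y=0$ if $d=4$, such that
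$$\Big\|\partial u(0)-|x|^{-\frac{d+1}2}Y\Big(\frac x{|x|}\Big)\Big\|_{L^2(|x|>R)}\lesssim R^{-3/5},\qquad R\ge1.$$
\end{theorem}

\begin{remark}
Thus \eqref{channel} holds with $A=0$ whenever $R\int_{|x|>R}|\partial u(0)|^2$ has no finite limit as $R\to\infty$. Asymptotics of \emph{radial} nonradiative solutions are obtained in \cite{DKMdecay,CDKM}. Small nonradial ones, for $A>0$ and odd $d$, are described in \cite{CL2}.
\end{remark}

\begin{remark}
We do not exclude (B2). That is the problem of inelasticity of soliton collisions, for which see \cite{MM}. For the compactly supported perturbations treated in \cite{LRY}, that paper gives (B1) at all energies and with explicit $A$, which Theorem \ref{main} does not recover.
\end{remark}

We now state the application.

\begin{corollary}[Rigidity conjecture]\label{rigid}
For $3\le d\le5$, every solution of \eqref{nlw} with the compactness property is a travelling wave.
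\end{corollary}

\begin{remark}
For $d=3$ the corollary is due to \cite{CHS}. That paper also uses an estimate involving both time directions, and the case $d=3$ of Theorem \ref{main} should be regarded as a variant of it. The new cases are $d=4,5$. Proposition \ref{key} below also shows that a solution which is a pure multi-bubble with zero velocities in both time directions is stationary. For radial solutions this is \cite[Proposition 1.6]{JL}.
\end{remark}

We use two tools. The first is the self-similar energy of Merle and Zaag \cite{MZ}, in the critical form used in \cite{KM,DJKM}. We place the vertex of its cone at distance $T$ in the past, then at distance $T$ in the future, and add the two monotonicity formulas. The virial terms cancel, and at order $1/T$ we obtain a bound for $\iint|(\partial_t+\ell\cdot\nabla)u|^2$ by a functional of the tail of the data. The second tool, which controls this tail, is a Mellin transform solution of the equations expressing the absence of radiation in $\{|x|>|t|\}$. The underlying exterior energy formulas come from \cite{CKS,De,CL}. They are not coercive in even dimensions, and for $d=4$ we overcome this by an Osgood-type argument that uses the finiteness of the energy.

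Section \ref{s2} collects known results and two weighted linear estimates. Theorem \ref{decay} is proved in Section \ref{s3}. Section \ref{s4} treats the self-similar energy, and Section \ref{s5} completes the proofs.

\section{Preliminaries}\label{s2}

We put
$$a=\tfrac{d-2}2,\quad p=\tfrac{d+2}{d-2},\quad2^*=\tfrac{2d}{d-2},\quad f(u)=|u|^{p-1}u,\quad F(u)=\tfrac1{2^*}|u|^{2^*}.$$
We write $r=|x|$, $\omega=x/r$, $\Box=\partial_t^2-\Delta$, and $\nabla^\perp$ for the angular part of $\nabla$. Let $X=L^p_tL^{2p}_x$, so that $\|f(u)\|_{L^1L^2(\Omega)}=\|u\|_{X(\Omega)}^p$. Solutions are continuous in $\dot H^1\times L^2$ and lie in $X$ locally in time. We use freely the Strichartz estimates, the small-data theory, finite speed of propagation, and the exterior inequalities
$$\|g/r\|_{L^2(r>R)}+\|g\|_{L^{2^*}(r>R)}\lesssim\|\nabla g\|_{L^2(r>R)}.$$
Implicit constants may depend on $u$ and $\ell$.

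\subsection{Exterior energy}

\begin{lemma}\label{ext}
Let $u$ be global and $A\in\R$. If $\inf_{t\ge0}\int_{r>A+t}|\partial u|^2=0$, then this integral tends to $0$ as $t\to+\infty$, and $u\in X(\{t\ge0,\ r>A+t\})$.
\end{lemma}
\begin{proof}
Given a small $\delta>0$, take $t_0$ at which the integral is below $\delta^2$. Extend the data from $\{r>A+t_0\}$ to $\R^d$ with norm $O(\delta)$. The resulting solution is global, has energy norm and $X$ norm $O(\delta)$, and equals $u$ on $\{t\ge t_0,\ r>A+t\}$.
\end{proof}

The next lemma is a localized form of Levine's concavity argument; compare \cite{DKM13}.

\begin{lemma}\label{levine}
If $u$ is global and $\int_{r>t}|\partial u|^2\to0$ as $t\to+\infty$, then $\liminf_{t\to+\infty}\|\partial u(t)\|_2<\infty$.
\end{lemma}
\begin{proof}
Let $0\le\phi\le1$ be smooth, equal to $1$ on $r\le1$ and to $0$ on $r\ge2$. Set $I=\int\phi(x/t)u^2$ and $J=\int\phi(x/t)u\,\partial_tu$. By the hypothesis and the exterior inequalities, $I'=2J+o(t)$ and
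$$J'=\Big(2+\frac2{d-2}\Big)\|\partial_tu\|_2^2+\frac2{d-2}\|\nabla u\|_2^2-2^*E+o(1).$$
Suppose that $\|\partial u(t)\|_2\to\infty$. Then $J/t\to\infty$, so $I'=(2+o(1))J$. For large $t$ we also have $J'\ge\frac52\|\partial_tu\|_2^2\ge\frac52J^2/I$, hence $J'/J\ge\frac98I'/I$. This gives $I'\gtrsim I^{9/8}$, so $I$ blows up in finite time, which is absurd.
\end{proof}

We quote two results. For $g\in L^2(\R^d)$ define
$$\mathcal T_\vartheta g(s,\omega)=\int_\R e^{i\nu s}|\nu|^{\frac{d-1}2}e^{-i\vartheta\sgn\nu}\,\hat g(\nu\omega)\,d\nu,\qquad(s,\omega)\in\R\times\Sp.$$
Let $v$ be a free wave of finite energy, $g_0=|D|v(0)$, $g_1=\partial_tv(0)$ and $\vartheta=\frac{(d-1)\pi}4$. By \cite[Theorem 1.1]{CL} (see also \cite[Proposition 1.1]{CL2}),
\begin{equation}\label{rad}
\lim_{t\to\pm\infty}\int_{r>A+|t|}|\partial v|^2dx=c_d\big\|\mathcal T_{\vartheta-\pi/2}\,g_0\mp\mathcal T_\vartheta g_1\big\|^2_{L^2((A,\infty)\times\Sp)},
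\end{equation}
where $c_d>0$. As $A\to-\infty$, the right side tends to $\|\partial v(0)\|_2^2$.

Next, let $u$ be a bounded global solution. By \cite[Theorem 1.1, Case II]{DJKM}, there are times $t_n\to+\infty$, a free wave $v_L$, and nonzero travelling waves $Q^j_{\ell_j}$, $1\le j\le J$, with $J\ge0$, such that
\begin{equation}\label{res}
\partial u(t_n)=\partial v_L(t_n)+\sum_{j=1}^J(\lambda_n^j)^{-d/2}(\partial Q^j_{\ell_j})\Big(0,\frac{x-x_n^j}{\lambda_n^j}\Big)+o_{L^2}(1).
\end{equation}
Here $\lambda_n^j/t_n\to0$ and $x_n^j/t_n\to\ell_j$, and $\lambda_n^j/\lambda_n^k+\lambda_n^k/\lambda_n^j+|x_n^j-x_n^k|/\lambda_n^j\to\infty$ for $j\ne k$. The same holds along a sequence $t_n\to-\infty$.

\subsection{Weighted estimates for the linear equation}

Put $\gamma=\frac2{d+2}$. The first estimate trades angular regularity for decay, in the spirit of \cite{St}.

\begin{lemma}\label{wstr}
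Every free wave $v$ satisfies
$$\|(|t|+r)^\gamma v\|_X\lesssim\|\partial v(0)\|_2^{1-\gamma}\,\|r\,\partial v(0)\|_2^\gamma.$$
\end{lemma}
\begin{proof}
Let $\frac1q=\frac12-\frac2{(d-1)p}$ and $\alpha=\frac1q-\frac1{2p}$. Then $(d-1)\alpha=\gamma$, and $(p,q)$ is a sharp admissible pair with regularity $s=1-d\alpha>0$. Let $v_\nu$ be the Littlewood--Paley pieces of $v$, and put
$$\e_\nu=\|\partial v_\nu(0)\|_2,\qquad\eta_\nu=\|r\,\partial v_\nu(0)\|_2+\e_\nu/\nu.$$
Hardy's inequality in the Fourier variable gives $\|\eta_\nu\|_{\ell^2}\lesssim\|r\,\partial v(0)\|_2$.

Let $\Gamma$ range over $1$, $x_i\partial_j-x_j\partial_i$, $t\partial_i+x_i\partial_t$ and $t\partial_t+x\cdot\nabla$. Each $\Gamma v_\nu$ is a free wave of frequency $\nu$ whose data have norm $O(\eta_\nu)$ in $L^2\times\dot H^{-1}$. Hence, in the norm of $L^p_tL^q_x$,
\begin{equation}\label{sharp}
\nu\|v_\nu\|+\|\nabla v_\nu\|\lesssim\nu^s\e_\nu,\qquad\|\Gamma v_\nu\|\lesssim\nu^s\eta_\nu.
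\end{equation}

We claim that $\|(|t|+r)^\gamma v_\nu\|_X\lesssim\e_\nu^{1-\gamma}\eta_\nu^\gamma$. On $\{|t|+r\le4/\nu\}$ this follows from $\|v_\nu\|_X\lesssim\e_\nu$. At fixed $t$, cover the remaining set by dyadic annuli of radius $R\gtrsim|t|+1/\nu$ and, if $|t|\gtrsim1/\nu$, by the ball $\{r\le R=|t|/2\}$. On the annuli $|\nabla^\perp v_\nu|\lesssim R^{-1}\sum|\Gamma v_\nu|$, and on the ball the whole gradient obeys this bound. Apply the anisotropic Gagliardo--Nirenberg inequality $\|g\|_{2p}\lesssim\|g\|_q^{1-d\alpha}\prod_i\|\partial_ig\|_q^\alpha$ in local charts. On each of these sets it gives
$$R^\gamma\|v_\nu\|_{2p}\lesssim\|v_\nu\|_q^{1-d\alpha}\big(\|\nabla v_\nu\|_q+\nu\|v_\nu\|_q\big)^\alpha\Big(\sum\|\Gamma v_\nu\|_q\Big)^\gamma,$$
with the right side taken over a slightly larger set. Sum over the sets and integrate in $t$, using H\"older's inequality and \eqref{sharp}. The powers of $\nu$ cancel, and the claim follows.

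Finally, $(|t|+r)^{2p\gamma}$ is an $A_{2p}$ weight uniformly in $t$. The weighted square function estimate \cite{Ku} and $p\ge2$ allow us to sum the claim in $\ell^2$.
\end{proof}

The second estimate is the $r^p$ inequality of Dafermos and Rodnianski \cite{DR} with exponent $\frac12$. For $0<R_1<R_2$ let $\Sigma=\{t>0,\ R_1<r-t<R_2\}$ and $L=\partial_t+\partial_r$, and set
$$\|v\|_\Sigma^2=\iint_\Sigma\big(r^{1/2}|Lv|^2+|\nabla^\perp v|^2+r^{-3/2}v^2\big)dx\,dt+\|v\|^2_{L^{2^*}(\Sigma)}.$$

\begin{lemma}\label{rp}
If $v(0)\in L^{2^*}(r>R_1)$, then
$$\|v\|_\Sigma\lesssim\|r^{1/4}\partial v(0)\|_{L^2(r>R_1)}+\|r^{1/4}\Box v\|_{L^1L^2(t>0,\ r>t+R_1)}.$$
\end{lemma}
\begin{proof}
By Duhamel's formula and density, it suffices to consider a free wave with smooth compactly supported data at a time $t_0\ge0$. We bound the integrals over one cone $C=\{t>t_0,\ r=t+R\}$, $R_1<R<R_2$, in terms of $N=\int_{r>t_0+R}r^{1/2}|\partial v(t_0)|^2$.

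The energy identity controls $\int_C|\nabla^\perp v|^2$. Let $\Psi=r^{(d-1)/2}v$, $\underline L=\partial_t-\partial_r$, $\mu=\frac{(d-1)(d-3)}4\ge0$ and $G=|\nabla_\omega\Psi|^2+\mu\Psi^2$. Multiplying $L\underline L\Psi=r^{-2}(\Delta_\omega-\mu)\Psi$ by $2r^{1/2}L\Psi$ gives
$$\int_{\Sp}\Big[\underline L\big(r^{1/2}(L\Psi)^2\big)+L\big(r^{-3/2}G\big)+\tfrac12r^{-1/2}(L\Psi)^2+\tfrac32r^{-5/2}G\Big]d\omega=0.$$
Integrate over the exterior of $C$ and use Hardy's inequality at time $t_0$. This yields $\int_Cr^{1/2}(L\Psi)^2dr\,d\omega\lesssim N$. Hardy's inequality along the generators of $C$, with the trace inequality on the initial sphere, then yields $\int_Cr^{-3/2}\Psi^2dr\,d\omega\lesssim N$. These two bounds control the terms $r^{1/2}|Lv|^2$ and $r^{-3/2}v^2$. For the $L^{2^*}$ norm, apply Sobolev's inequality to $x\mapsto v(|x|-R,x)$, whose gradient is $\omega Lv+\nabla^\perp v$.
\end{proof}

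\section{Decay of nonradiative solutions}\label{s3}

In this section $u$ satisfies the hypothesis of Theorem \ref{decay}. By Lemma \ref{ext}, $u\in X(\{r>|t|\})$ and $\int_{r>|t|}|\partial u|^2\to0$ as $t\to\pm\infty$.

Let $\tilde u$ solve $\Box\tilde u=\mathbf 1_{r>|t|}f(u)$ with data $(u_0,u_1)$. Then $\tilde u$ has bounded energy norm, $\tilde u\in X(\R^{1+d})$, and $\tilde u=u$ for $r>|t|$. Put $h=f(\tilde u)\in L^1L^2$. The solution of $\Box\bar u=h$ with data $(u_0,u_1)$ also equals $u$ for $r>|t|$, and it scatters as $t\to\pm\infty$. Write $g_0=|D|u_0$ and $g_1=u_1$. In the notation of \eqref{rad}, the two scattering states of $\bar u$ correspond to $g_i^\pm=g_i+\varphi_i^\pm$, where
$$\varphi_0^\pm=-\int_0^{\pm\infty}\sin(t|D|)h\,dt,\qquad\varphi_1^\pm=\int_0^{\pm\infty}\cos(t|D|)h\,dt.$$
Therefore
\begin{equation}\label{norad}
\mathcal T_{\vartheta-\pi/2}\,g_0^\pm\mp\mathcal T_\vartheta g_1^\pm=0\qquad\text{for }s>0.
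\end{equation}
By a \emph{source term} we mean a finite complex linear combination of the even and odd parts of the $\varphi_i^\pm$ and of their Riesz transforms.

Let $S_0=\{|t|+r\le2\}$ and $S_k=\{2^{k-1}\le|t|+r\le2^{k+1}\}$ for $k\ge1$. Let $(\zeta_k)$ be a subordinate partition of unity with $|\nabla\zeta_k|\lesssim2^{-k}$. Denote by $[g]_k$ the $L^2$ norm of $g$ on $S_k\cap\{t=0\}$, and set
$$c_k=[\partial u(0)]_k+[u_0/r]_k,\qquad n_k=\|\tilde u\|_{X(S_k)}.$$
Split the data and the right side of the equation for $\tilde u$ with the $\zeta_j$. The pieces with $j>k+2$ do not influence $S_k$. We estimate the others by Lemma \ref{wstr}, or by the plain Strichartz estimate if $|j-k|\le2$, and get
\begin{equation}\label{nk}
n_k\lesssim\sum_{j\le k+2}2^{-\gamma(k-j)}(c_j+n_j^p).
\end{equation}
We have $(c_j)\in\ell^2$, and $(n_j^p)\in\ell^2$ by Minkowski's inequality. Hence
\begin{equation}\label{l2}
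\sum_kn_k^2<\infty.
\end{equation}
Define $N_j=n_j^p$ if $d$ is odd, and $N_j=n_j^3\log(e+1/n_j)$ if $d=4$ (with $N_j=0$ if $n_j=0$). Since $p>2$, we have $(N_j)\in\ell^1$.

\begin{lemma}\label{source}
Every source term $\varphi$ satisfies
$$\Big(\sum_{i\ge k}[\varphi]_i^2\Big)^{1/2}\lesssim\sum_j\min(1,2^{j-k})N_j.$$
If $d=4$, the same bound holds for $\sum_{i\ge k}[\varphi]_i$.
\end{lemma}
\begin{proof}
Write $\varphi=\sum\varphi^{(j)}$, where $\varphi^{(j)}$ is generated by $\zeta_jh$. Differentiation on the Fourier side and Hardy's inequality show that $\|re^{it|D|}g\|_2\lesssim\|(r+|t|)g\|_2$ and that the Riesz transforms are bounded on $L^2(r^2dx)$. Thus
$$\|\varphi^{(j)}\|_2\lesssim n_j^p,\qquad\|r\varphi^{(j)}\|_2\lesssim2^jn_j^p.$$
This proves the first claim, and also $\sum_{i\ge\max(j,k)}[\varphi^{(j)}]_i\lesssim\min(1,2^{j-k})n_j^p$.

Now let $d=4$ and $i\le j$. Let $\phi$ be a unit vector of $L^2$ supported in $S_i\cap\{t=0\}$. The pairing $\langle\varphi^{(j)},\phi\rangle$ is a finite sum of integrals $\iint_{\pm t>0}\zeta_j\tilde u^3\dv\mathbf z$. Here $\mathbf z$ is a vector of free waves, and $\partial\mathbf z(0)$ is obtained from $\phi$ by reflections and Riesz transforms. So $\|\partial\mathbf z(0)\|_2\lesssim1$ and $\|r\,\partial\mathbf z(0)\|_2\lesssim2^i$. Integrating by parts in $x$ and using Lemma \ref{wstr}, with $X=L^3L^6$, we find
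$$[\varphi^{(j)}]_i\lesssim2^{-\gamma(j-i)}n_j^2\sup_t\big(\|\nabla\tilde u\|_2+\|\tilde u/r\|_2\big)\lesssim2^{-\gamma(j-i)}n_j^2.$$
Hence $\sum_{i\le j}[\varphi^{(j)}]_i\lesssim\sum_{i\le j}\min(n_j^3,2^{-\gamma(j-i)}n_j^2)\lesssim N_j$, which proves the second claim.
\end{proof}

We next solve \eqref{norad} for the data. Identify $g\in L^2(\R^d)$ with the function $G\in L^2(\R\times\Sp)$ given by $g=r^{-d/2}G(\log r,\omega)$. Let $H_b$ act on $G$ by convolution in $y=\log r$ with
$$\kappa_b(y)=\mathrm{p.v.}\,\frac{e^{by}}{\sinh y}.$$

\begin{lemma}\label{mellin}
The even part and the odd part of each component of $\partial u(0)$ have the form $\varphi+H_b\varphi'$, with source terms $\varphi$ and $\varphi'$. Here $b\in\{\frac12,-\frac12\}$ if $d$ is odd, and $b\in\{0,-1\}$ if $d=4$.
\end{lemma}
\begin{proof}
For $\sigma\in\R$ put $z=\frac12-i\sigma$ and $g^\sharp(\sigma,\omega)=\int_0^\infty\nu^{d/2+i\sigma}\hat g(\nu\omega)\frac{d\nu}\nu$. From $\int_0^\infty s^{z-1}e^{\pm i\nu s}ds=\Gamma(z)\nu^{-z}e^{\pm i\pi z/2}$ we get
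$$\int_0^\infty s^{z-1}\mathcal T_\vartheta g(s,\omega)\,ds=\Gamma(z)\big(e^{i\Theta}g^\sharp(\sigma,\omega)+e^{-i\Theta}g^\sharp(\sigma,-\omega)\big),$$
where $\Theta=\frac{\pi z}2-\vartheta=\frac{(2-d)\pi}4-\frac{i\pi\sigma}2$. This holds first for $\hat g\in C_c^\infty(\R^d\setminus\{0\})$, and then for $g\in L^2$ and almost every $\sigma$ by Plancherel's theorem. For $\mathcal T_{\vartheta-\pi/2}$, replace $\Theta$ by $\Theta+\frac\pi2$. So \eqref{norad} becomes
\begin{align*}
\sin\Theta\,(g_0^\pm)^\sharp\pm\cos\Theta\,(g_1^\pm)^\sharp&=0\quad\text{for the even parts},\\
\cos\Theta\,(g_0^\pm)^\sharp\mp\sin\Theta\,(g_1^\pm)^\sharp&=0\quad\text{for the odd parts}.
\end{align*}
Add and subtract the equations for the two signs. Each even or odd part $g$ of $g_0$ or $g_1$ then satisfies $g^\sharp=\varphi^\sharp+m\,\varphi'^\sharp$, with $m=\tan\Theta$ or $m=\cot\Theta$. Up to a constant factor, which we absorb in $\varphi'$,
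$$m(\sigma)=-i\pi\tanh\frac{\pi(\sigma+ib)}2,$$
with $b$ as in the statement.

Both $g\mapsto g^\sharp$ and the Fourier transform of $G$ in $y$ turn the dilation $g\mapsto\lambda^{d/2}g(\lambda\,\cdot)$ into multiplication by $\lambda^{i\sigma}$. So a multiplier in $\sigma$ defines the same operator in both representations, and it commutes with the Riesz transforms. (For $b=-1$ we apply this to the bounded multiplier $1/m$.) Consequently, for each even or odd part of a component of $\partial u(0)$, we have $\hat G=\hat\Phi+m\hat\Phi'$, where $\Phi,\Phi'$ correspond to source terms.

If $|b|<1$, then $m$ is the Fourier transform of $\kappa_b$, and we are done. If $b=-1$, write $\kappa_{-1}=\kappa_*-2\cdot\mathbf 1_{y<0}$, where $\kappa_*=\mathrm{p.v.}(\coth y-\sgn y)$ has the bounded Fourier transform $m+2i/\sigma$. Then $G-\Phi-\kappa_**\Phi'$ lies in $L^2$ and has $y$-derivative $2\Phi'$. By Lemma \ref{source}, $\Phi'$ is integrable at $y=+\infty$ with values in $L^2(\Sp)$. So this function equals $-2\int_y^\infty\Phi'$, that is, $G=\Phi+\kappa_{-1}*\Phi'$.
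\end{proof}

Each $\kappa_b$ is the sum of a compactly supported distribution with bounded Fourier transform and a bounded function $\kappa_b^1$. This function is integrable unless $b=-1$. As $y\to+\infty$,
\begin{equation}\label{ker}
\kappa^1_{1/2}(y)=2e^{-y/2}+O(e^{-y}),\qquad\kappa_b^1(y)=O(e^{-y})\quad\text{for }b\ne\tfrac12.
\end{equation}

\begin{proof}[Proof of Theorem \ref{decay}]
\textbf{Step 1}: a closed inequality. Fix $0<\delta<\gamma$, and note that $\gamma<\frac12$. Put
$$Z_k=Z_k^++Z_k^-,\qquad Z_k^+=\sum_{j\ge k}N_j,\qquad Z_k^-=\sum_{j<k}2^{-\delta(k-j)}N_j.$$
Then $Z_k$ decreases to $0$, and $Z_j\le2^{\delta(k-j)}Z_k$ for $j\le k$. We may assume $Z_k>0$, since otherwise $\tilde u=0$. Lemmas \ref{source} and \ref{mellin}, with the above description of $\kappa_b$, give
$$\|\partial u(0)\|_{L^2(r>2^k)}\lesssim Z_k\quad(d\text{ odd}),\qquad[\partial u(0)]_k\lesssim Z_k\quad(d=4).$$
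Integrating $\partial_ru_0$ from infinity gives $[u_0/r]_k\lesssim\sum_{j\ge k}2^{-a(j-k)}[\nabla u_0]_j$. So $(\sum_{j\ge k}c_j^2)^{1/2}\lesssim Z_k$ for odd $d$, and $c_k\lesssim Z_k$ for $d=4$. By \eqref{nk} and $\delta<\gamma$,
\begin{equation}\label{closed}
\Big(\sum_{j\ge k}n_j^2\Big)^{1/2}\lesssim Z_k\quad(d\text{ odd}),\qquad n_k\lesssim Z_k\quad(d=4).
\end{equation}
In both cases $N_k=o(Z_k)$. Also $Z^-_{k+1}=2^{-\delta}(Z_k^-+N_k)$ and $Z^+_{k+1}=Z_k^+-N_k$.

\smallskip
\textbf{Step 2}: $Z_k^+\le Z_k^-$ for all large $k$.

{\sc Case I}: $d$ odd. Since $p>2$, \eqref{closed} gives $Z_k^+\lesssim Z_k^p=o(Z_k)$.

{\sc Case II}: $d=4$. Suppose that $Z_k^+>Z_k^-$ for some large $k$. Then $N_k=o(Z_k^+)$, so
$$Z_{k+1}^+=(1-o(1))Z_k^+>(2^{-\delta}+o(1))Z_k^+\ge Z_{k+1}^-.$$
The inequality therefore persists, and $n_j\lesssim Z_j^+$ for all $j\ge k$. As $x\log(e+1/x)$ is increasing, $N_j\lesssim n_j^2Z_j^+\log(1/Z_j^+)$. Hence
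$$\log\log\frac1{Z_{j+1}^+}-\log\log\frac1{Z_j^+}\lesssim n_j^2.$$
By \eqref{l2}, this contradicts $Z_j^+\to0$.

\smallskip
\textbf{Step 3}: conclusion. By Step 2, $Z_{k+1}^-\le(2^{-\delta}+o(1))Z_k^-$. Since $\delta<\gamma$ was arbitrary, $n_k\lesssim2^{-\delta'k}$ for every $\delta'<\gamma$. As $p\gamma=\frac2{d-2}\ge\frac23$, we obtain
\begin{equation}\label{fdecay}
\|f(u)\|_{L^1L^2(S_k\cap\{r>|t|\})}\le N_k\lesssim2^{-3k/5}.
\end{equation}
By Lemma \ref{source}, every source term has $[\varphi]_k\lesssim2^{-3k/5}$. By \eqref{ker}, so does $H_b\varphi'$ when $b\ne\frac12$. When $b=\frac12$, the function $\kappa^1_{1/2}-2e^{-y/2}$ is $O(e^{-y})$ for $y>0$ and $O(e^{-y/2})$ for $y<0$. Since $\frac12<\frac35<1$, the same bound holds after subtracting
$$2e^{-y/2}\int_\R e^{y'/2}\Phi'(y',\omega)\,dy'.$$
This integral converges in $L^2(\Sp)$, and the term corresponds to a function of the form $r^{-(d+1)/2}Y(\omega)$. It does not occur for $d=4$.
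\end{proof}

\section{The self-similar energy with a distant vertex}\label{s4}

Fix $\ell$ with $|\ell|<1$. In this section $u$ is a global solution with the following property.
\begin{itemize}
\item[(H)] There are times $t_n^\pm\to\pm\infty$ such that $\sup_n\|\partial u(t_n^\pm)\|_2<\infty$ and, for every $\e>0$,
$$\int_{|x-\ell t_n^\pm|>\e|t_n^\pm|}|\partial u(t_n^\pm)|^2dx\to0.$$
\end{itemize}
Taking $\e=1-|\ell|$, we see that Section \ref{s3} applies to $u$. Instead of moving the vertex, we rescale. The solutions $u_T(t,x)=T^au(Tt,Tx)$, $T\ge1$, satisfy (H) and have the same $E$ and $P$ as $u$.

Choose $|\ell|<R_1<R_2<1$ and a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,R_1]$ and to $0$ on $[R_2,\infty)$. Set
$$K=\partial_t+\ell\cdot\nabla,\qquad\Lambda=t\partial_t+x\cdot\nabla+a,\qquad\tau_0=\sqrt{1-|\ell|^2},$$
$$\chi_\pm=\chi(|x\pm\ell|-|t|),\qquad\tau_\pm=\sqrt{(1+|t|)^2-|x\pm\ell|^2},$$
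$$D(v)=\sum_\pm\iint_{\pm t>0}\frac{\chi_\pm}{\tau_\pm^3}\big((\Lambda\pm K)v\big)^2dx\,dt.$$
Let $\|\cdot\|_{\Sigma_\pm}$ be the norm of Lemma \ref{rp} on $\{\pm t>0,\ R_1<|x\pm\ell|-|t|<R_2\}$, in polar coordinates centred at $\mp\ell$, with time reversed for $\Sigma_-$. Put
$$\|v\|_*^2=\int\min(r^2,1)|\partial v(0)|^2dx+\|v\|_{\Sigma_+}^2+\|v\|_{\Sigma_-}^2.$$

\begin{lemma}\label{blow}
Let $V_T=T^{1/2}u_T$. There is a free wave $U$ on $\{r>|t|\}$, homogeneous of degree $-\frac{d-1}2$, such that $\|U\|_*<\infty$ and
$$\|V_T-U\|_*\to0,\qquad\partial V_T\to\partial U\ \text{ in }L^2_{\rm loc}(\{r>|t|\})$$
as $T\to\infty$. If $d=4$, then $U=0$.
\end{lemma}
\begin{proof}
By Theorem \ref{decay} and the exterior Sobolev inequality, the data of $V_T$ converge on every set $\{r>c\}$, $c>0$, to homogeneous data with $\partial U(0)=r^{-(d+1)/2}Y$. Let $U$ be the free wave with these data. The norm $\|\partial(V_T-U)(0)\|_{L^2(r>\rho)}$ is $O(T^{-1/10}\rho^{-3/5})$ for $\rho\ge1/T$, and $O(\rho^{-1/2})$ for $\rho\le1/T$. It follows that
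$$\int\min(r^2,1)|\partial(V_T-U)(0)|^2\to0,\qquad\|r^{1/4}\partial(V_T-U)(0)\|_{L^2(r>c)}\to0.$$
By \eqref{fdecay}, $\|r^{1/4}\Box V_T\|_{L^1L^2(r>|t|+c)}\lesssim_cT^{-1/10}$. We conclude by the energy estimate, and by Lemma \ref{rp} with $c=R_1-|\ell|$.
\end{proof}

We now take $v=u_T$ and $t\ge0$. We use the variables $\theta=t+1$, $\xi=x+\ell$, $\rho=|\xi|$ and $\tau=\tau_+$. Put
$$w=(\Lambda+K)v=(\theta\partial_t+\xi\cdot\nabla+a)v,\qquad e=\tfrac12|\partial v|^2-F(v),\qquad\mathcal L=e-v_t^2,$$
$$J^0=\theta e+v_t(\xi\cdot\nabla v+av),\qquad J=\xi\mathcal L-w\nabla v.$$
Multiplying \eqref{nlw} by $w$ gives $\partial_tJ^0+\dv J=\mathcal L$. This is justified by mollification, since $f(v)\in L^1_{\rm loc}L^2$. Moreover,
$$-\theta J^0+\xi\cdot J=-\tau^2\mathcal L-w(w-av),\qquad\partial_t\frac{\theta v^2}{\tau^3}+\dv\frac{\xi v^2}{\tau^3}=\frac{2vw}{\tau^3}.$$
Hence, for $\rho<\theta$,
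\begin{equation}\label{mono}
\partial_t\mathcal H+\dv\mathcal F=-\frac{w^2}{\tau^3},\qquad\mathcal H=\frac{J^0}\tau-\frac{a\theta v^2}{2\tau^3},\quad\mathcal F=\frac J\tau-\frac{a\xi v^2}{2\tau^3}.
\end{equation}

\begin{lemma}\label{mass}
Let $t_n=t_n^+/T$ and $M=(E+\ell\cdot P)/\tau_0$. Then
$$\liminf_{n\to\infty}\int\chi_+\mathcal H(t_n)\,dx\ge M.$$
If $d=3$ and $u=Q_\ell$, with $Q$ a rescaling of $\pm W$, then the integral converges to $M$.
\end{lemma}
\begin{proof}
At time $t_n$ put $y=\xi/\theta$, $\psi(y)=\theta^av$ and $\psi_1(y)=\theta^{a+1}v_t$. Adding and subtracting $\dv(a\xi v^2/2\theta\tau)$, we find
\begin{equation}\label{ss}
\int\chi_+\mathcal H\,dx=\int\frac{\chi_+\,\mathcal E}{\sqrt{1-|y|^2}}\,dy+\frac a2\int\chi'(\rho-t)\frac{\rho v^2}{\theta\tau}\,dx,
\end{equation}
where
$$\mathcal E=\tfrac12(\psi_1+y\cdot\nabla\psi+a\psi)^2+\tfrac12\big(|\nabla\psi|^2-(y\cdot\nabla\psi)^2\big)+\tfrac12a(a+1)\psi^2-F(\psi).$$

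On $\Sigma_+$ we have $\theta\sim\rho\sim\tau^2$. So the last term of \eqref{ss} is bounded by a multiple of $I(t)=\theta^{-1/2}\int|\chi'(\rho-t)|v^2dx$. We have $\int_0^\infty(|I'|+I/\theta)\,dt\lesssim\|v\|^2_{\Sigma_+}$, which is finite by Lemma \ref{rp}, Theorem \ref{decay} and \eqref{fdecay}. Therefore $I(t)\to0$.

By (H), $(\psi,\psi_1)$ is bounded in $\dot H^1\times L^2$, and it tends to $0$ in that norm outside every neighbourhood of $y=\ell$. In particular $\psi\to0$ in $L^2_{\rm loc}$, and in $L^{2^*}$ away from $\ell$. Let $y_*=(1+|\ell|)/2$. On $\{|y|\le y_*\}$ we have $\chi_+=1$ for large $n$, and
$$\mathcal E=\tfrac12(\psi_1^2+|\nabla\psi|^2)-F(\psi)+\psi_1\,y\cdot\nabla\psi+o_{L^1}(1).$$
By conservation of $E$ and $P$, this ball contributes $M+o(1)$ to \eqref{ss}.

Let $S$ be a sphere $\{|y|=\text{const}\}$ with $y_*<|y|<1$, and let $q=\frac{2(d-1)}{d-2}$. The Gagliardo--Nirenberg inequality on $S$ and the trace inequality give
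$$\int_S|\psi|^{2^*}\lesssim\|\psi\|_{L^q(S)}^{2^*-2}\|\psi\|_{H^1(S)}^2\lesssim\|\nabla\psi\|_{L^2(|y|>y_*)}^{2^*-2}\int_S\big(|\nabla^\perp\psi|^2+\psi^2\big).$$
Since $|\nabla\psi|^2-(y\cdot\nabla\psi)^2\ge|\nabla^\perp\psi|^2$, we get $\int_S\mathcal E\ge0$ for all such $S$ when $n$ is large. As $\chi_+$ is radial in $y$, the first claim follows.

In the case of the second claim, $\psi$, $\nabla\psi$ and $\psi_1$ are $O(\theta^{-1/2})$ on $\{y_*<|y|<1\}$, so that this region contributes $o(1)$.
\end{proof}

\begin{lemma}\label{two}
There is a quadratic form $\mathcal Q$, depending only on $d$, $\ell$ and $\chi$ and continuous for $\|\cdot\|_*$, such that
\begin{equation}\label{twoeq}
\limsup_{T\to\infty}D(V_T)\le\mathcal Q(U).
\end{equation}
If $d=3$ and $u=Q_\ell$, with $Q$ a rescaling of $\pm W$, then $D(V_T)\to\mathcal Q(U)$.
\end{lemma}
\begin{proof}
Multiply \eqref{mono} by $\chi_+$, integrate over $0<t<t_n$, and use Lemma \ref{mass}:
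\begin{equation}\label{one}
\iint_{t>0}\frac{\chi_+w^2}{\tau^3}\le\int\chi_+\mathcal H(0)\,dx-M-\iint_{t>0}\chi'(\rho-t)\Big(\mathcal H-\frac\xi\rho\cdot\mathcal F\Big).
\end{equation}
With $L=\partial_t+\partial_\rho$, a direct computation gives
$$\mathcal H-\frac\xi\rho\cdot\mathcal F=\frac1\tau\Big[\frac{\theta+\rho}2(Lv)^2+av\,Lv+(\theta-\rho)\Big(\frac12|\nabla^\perp v|^2-F(v)\Big)\Big]-\frac{a(\theta-\rho)v^2}{2\tau^3}.$$
On $\Sigma_+$ we have $\theta-\rho\sim1$ and $\theta\sim\rho\sim\tau^2$. So the last integral in \eqref{one} converges absolutely. It is the sum of a quadratic form that is continuous for $\|\cdot\|_{\Sigma_+}$ and a term $O(\|v\|_{\Sigma_+}^{2^*})$.

The solution $v(-t)$ satisfies (H) with $-\ell$ in place of $\ell$, and has the same $M$. Add the corresponding inequality to \eqref{one}. The left sides add up to $D(v)$. The terms at $t=0$, including $-2M$, add up to
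\begin{equation}\label{init}
\int\Big[\alpha\,(e+v_t\,\ell\cdot\nabla v)+\beta\,v_t(x\cdot\nabla v+av)-\frac a2\Big(\frac{\chi_+}{\tau_+^3}+\frac{\chi_-}{\tau_-^3}\Big)v^2\Big]dx,
\end{equation}
where
$$\alpha=\frac{\chi_+}{\tau_+}+\frac{\chi_-}{\tau_-}-\frac2{\tau_0},\qquad\beta=\frac{\chi_+}{\tau_+}-\frac{\chi_-}{\tau_-}\qquad\text{at }t=0.$$
The function $\alpha$ is smooth, bounded and even, with $\alpha(0)=0$. The function $\beta$ is smooth, odd and supported in $\{r<2\}$. Thus $|\alpha|\lesssim\min(r^2,1)$ and $|\beta|\lesssim r$. The exterior Hardy inequality, summed over dyadic annuli, gives $\int_{r<2}v^2\lesssim\int\min(r^2,1)|\nabla v|^2$. So the quadratic part of \eqref{init} is continuous for $\|\cdot\|_*$.

Let $\mathcal Q$ be the sum of all the quadratic terms. We have shown that $D(u_T)\le\mathcal Q(u_T)+\mathcal N(u_T)$, where
$$|\mathcal N(u_T)|\lesssim\|u_T\|_*^{2^*}+\int\min(r^2,1)|u_T(0)|^{2^*}dx.$$
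By Lemma \ref{blow}, $\|u_T\|_*\lesssim T^{-1/2}$ for large $T$. By Theorem \ref{decay} and the exterior Sobolev inequality, the last integral is at most a multiple of $\int_0^1s\min(1,(Ts)^{-2^*/2})\,ds$. Since $2^*>2$, we get $\mathcal N(u_T)=o(1/T)$. Multiplying by $T$ gives $D(V_T)\le\mathcal Q(V_T)+o(1)$, and Lemma \ref{blow} yields \eqref{twoeq}.

In the case of the second claim, \eqref{one} and its time reversal are equalities, by Lemma \ref{mass}.
\end{proof}

\section{Proof of the main results}\label{s5}

\begin{proposition}\label{key}
Let $3\le d\le5$. A global solution satisfying {\rm(H)} is a travelling wave $Q_\ell$.
\end{proposition}
\begin{proof}
It suffices to show that $Ku=0$. Indeed, then $u=u_0(x-\ell t)$, and $u_0\circ B_\ell^{-1}$ is a stationary solution.

\smallskip
\textbf{Step 1}: $Ku\in L^2(\R^{1+d})$. For $\e>0$, let $D^\e$ be the part of $D$ coming from $\{|t|+r<\e\}$. Undoing the scaling,
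$$D^\e(V_T)=\sum_\pm\iint_{\pm t>0,\ |t|+r<\e T}\frac{\chi_\pm}{\tau_\pm^3}\Big(\frac tT,\frac xT\Big)\Big(Ku\pm\frac{\Lambda u}T\Big)^2dx\,dt.$$
By Fatou's lemma,
\begin{equation}\label{fatou}
\liminf_{T\to\infty}D^\e(V_T)\ge\tau_0^{-3}\|Ku\|^2_{L^2(\R^{1+d})}.
\end{equation}
With \eqref{twoeq}, this gives $\tau_0^{-3}\|Ku\|_{L^2}^2\le\mathcal Q(U)<\infty$. In particular, the proof is complete whenever $U=0$. This covers $d=4$.

\smallskip
\textbf{Step 2}: identification of $U$. For every compact set $C\subset\R^{1+d}\setminus\{0\}$, Step 1 gives
\begin{equation}\label{KV}
\|KV_T\|_{L^2(C)}=\|Ku\|_{L^2(TC)}\to0.
\end{equation}
So $KU=0$ on $\{r>|t|\}$, and $U=U_0(B_\ell(x-\ell t))$ there. As $U$ is a free wave, $U_0$ is harmonic on $\R^d\setminus\{0\}$. It is also homogeneous of degree $-\frac{d-1}2$. A nonzero homogeneous harmonic function of negative degree has degree at most $2-d$, and in the case of equality it is radial. Hence $U=0$ if $d=5$, which settles that case. If $d=3$, then
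$$U=\frac c{|B_\ell(x-\ell t)|}$$
for some $c\in\R$. We may assume $c\ne0$.

\smallskip
\textbf{Step 3}: the case $d=3$. Extend $U$ by the last formula to $\{x\ne\ell t\}$. We have
$$V_T(t,x)=V_T(0,x-\ell t)+\int_0^t(KV_T)\big(t',x-\ell(t-t')\big)\,dt'.$$
By \eqref{KV} and the convergence of the data, $V_T\to U$ in $L^2_{\rm loc}(\{x\ne\ell t\})$. So $(\Lambda\pm K)V_T\to(\Lambda\pm K)U$ in distributions on that set. Use weak lower semicontinuity on its compact subsets outside $\{|t|+r<\e\}$, use \eqref{fatou} inside, and let $\e\to0$. With \eqref{twoeq} we obtain
\begin{equation}\label{last}
\tau_0^{-3}\|Ku\|_{L^2}^2+D(U)\le\mathcal Q(U).
\end{equation}

It remains to compute $\mathcal Q(U)$. Let $Q$ be the rescaling of $\pm W$ with $|x|Q(x)\to c$ at infinity. The solution $Q_\ell$ satisfies (H), and $\widetilde V_T=T^{1/2}(Q_\ell)_T$ has the same limit $U$. By Lemma \ref{two}, $D(\widetilde V_T)\to\mathcal Q(U)$. On the other hand, $K\widetilde V_T=0$, $\Lambda\widetilde V_T\to\Lambda U$ pointwise off the line, and $|\Lambda\widetilde V_T|\lesssim|x-\ell t|^{-1}$. The function $\chi_\pm\tau_\pm^{-3}|x-\ell t|^{-2}$ is integrable on $\{\pm t>0\}$, because its integral in $x$ is $O((1+|t|)^{-3/2})$. By dominated convergence, $\mathcal Q(U)=D(U)<\infty$. Now \eqref{last} gives $Ku=0$.
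\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Statement (A)}: Suppose that for every $\e>0$ the integral tends to $0$ as $|t|\to\infty$. Lemma \ref{levine}, in both time directions, provides times $t_n^\pm$ for which (H) holds. This contradicts Proposition \ref{key}.

Now let $u$ be bounded, and suppose that the second assertion fails. Then there are times $t_n^+\ge0\ge t_n^-$ at which the integral with $\e=1/n$ is less than $1/n$. If either sequence had a finite accumulation point $t_*$, we would get $\partial u(t_*)=0$ and $u=0$. So $t_n^\pm\to\pm\infty$ and (H) holds, again a contradiction.

\smallskip
\textbf{Statement (B)}: Suppose that (B1) fails. By Lemma \ref{ext}, $\int_{r>A+|t|}|\partial u|^2\to0$ as $t\to\pm\infty$ for every $A$. Consider \eqref{res} in either time direction. The solitons carry no energy in $\{r>A+|t_n|\}$ in the limit. So the same is true of $v_L$, for every $A$, and $v_L=0$ by \eqref{rad}. Since $u\ne0$, the small-data theory gives $J\ge1$.

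Put $m_j=E(Q^j)\ge E(W)$ and $\gamma_j=(1-|\ell_j|^2)^{-1/2}$. The wave $Q^j_{\ell_j}$ has energy $\gamma_jm_j$ and momentum $-\gamma_jm_j\ell_j$, by the Pohozaev identities. By orthogonality of the parameters,
\begin{equation}\label{EP}
E=\sum_j\gamma_jm_j,\qquad P=-\sum_j\gamma_jm_j\ell_j.
\end{equation}
If in each time direction all the $\ell_j$ coincide, then in both directions they equal $\ell=-P/E$. Then (H) holds, contrary to Proposition \ref{key}. So in one direction two velocities differ. Finally, $\gamma_j\gamma_k(1-\ell_j\cdot\ell_k)\ge1$, with equality only if $\ell_j=\ell_k$. Therefore
$$E^2-|P|^2=\sum_{j,k}m_jm_k\gamma_j\gamma_k(1-\ell_j\cdot\ell_k)>\Big(\sum_jm_j\Big)^2\ge4E(W)^2.$$
This is (B2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Let $u\ne0$ have the compactness property. It is bounded, and it is global by \cite[Theorem 1]{DKMglobal} (see also \cite{LRY}). Consider \eqref{res} in either time direction. After translations, dilations and extraction, $\partial u(t_n)$ converges strongly in $L^2$ to some $g$, and $g\ne0$ by the small-data theory.

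In the same frame, $\partial v_L(t_n)$ tends weakly to $0$ by dispersion. By orthogonality, at most one soliton has a nonzero weak limit. So $g$ is a translate and dilate of one $\partial Q^j_{\ell_j}(0)$. Since
$$\|g\|_2^2=\lim_n\|\partial u(t_n)\|_2^2=\|\partial v_L(0)\|_2^2+\sum_j\|\partial Q^j_{\ell_j}(0)\|_2^2,$$
we get $v_L=0$ and $J=1$. By \eqref{EP}, the velocity is $-P/E$ in both time directions. Hence (H) holds, and Proposition \ref{key} shows that $u$ is a travelling wave.
\end{proof}

\end{document}
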